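\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools,mathrsfs}
\usepackage[margin=2.25cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Gm}{\mathbf{G}_{\mathrm{m}}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CJ}{\mathcal{J}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CQ}{\mathcal{Q}}
\newcommand{\FX}{\mathfrak{X}}
\newcommand{\Fg}{\mathfrak{g}}
\newcommand{\Fh}{\mathfrak{h}}
\newcommand{\SP}{\mathscr{P}}
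\newcommand{\cms}{/\!\!/}
\newcommand{\HO}{\mathrm{H}}
\newcommand{\IH}{\mathrm{IH}}
\newcommand{\IC}{\mathcal{IC}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Norm}{\mathrm{Norm}}
\newcommand{\Frac}{\mathrm{Frac}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\sgn}{\mathrm{sgn}}

\title{Cohomological integrality for arbitrary representations of reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove cohomological integrality for every representation of a connected reductive group, with no symmetry assumption. Parabolic induction decomposes the cohomology of the quotient stack into intersection cohomology groups of GIT quotients, and the multiplicities are the fractional ideals generated by the induction kernels. The same decomposition holds, at the level of sheaves, for every smooth stack of finite type with affine diagonal and a good moduli space. We deduce Hennecart's strong integrality conjecture for all weakly symmetric representations, and an abelianisation formula for intersection cohomology.
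\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Invariant theory}
A representation $V$ of a connected complex reductive group $G$ has two quotients. The cohomology of the stack $V/G$ is a polynomial ring which does not depend on $V$. The intersection cohomology of the affine variety $V\cms G$ is much more delicate: already for a torus, it is given by the $g$-polynomial of a polytope \cite{Sta87}. When stable points exist, $\IH^*(V\cms G)$ is a direct summand of $\HO^*(V/G)$, compare \cite{Woo01}. Kirwan computes the intersection cohomology of quotients through a sequence of blow-ups \cite{Kir86}, and Kiem locates it inside equivariant cohomology under a balancing condition on the weights \cite{Kie04}.

In this paper, we determine all the other summands of $\HO^*(V/G)$, for every $V$. Since the stacks $V/G$ are the local models of smooth stacks with good moduli spaces \cite{AHR20}, we treat these stacks at the same time.

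\subsection{Cohomological integrality}
For symmetric quivers, cohomological integrality was conjectured by Kontsevich and Soibelman \cite{KS11} and proved by Efimov \cite{Efi12}. Its relation with intersection cohomology was found in \cite{MR19,DM20}. Hennecart \cite[Theorem~1.1]{Hen24a} extended Efimov's theorem to \emph{weakly symmetric} representations of reductive groups, those having equally many weights on any two opposite rays. His \emph{strong integrality conjecture} \cite[Conjecture~6.3]{Hen24a} predicts that the finite-dimensional pieces of his decomposition are intersection cohomology groups. A sheaf version for symmetric quotient stacks is in \cite{Hen24b}.

The conjecture was proved for orthogonal representations by Bu, Davison, Ib\'a\~nez N\'u\~nez, Kinjo and P\u{a}durariu \cite{BDIKP25}, and for self-dual representations by Hennecart and Kinjo \cite{HK25}. Both papers also treat smooth stacks whose tangent spaces satisfy the corresponding condition. To our knowledge, \cite[Theorem~1.3]{HK25} is the strongest result available for smooth stacks. The problem of describing the decomposition for an arbitrary smooth stack is raised in \cite[\S1.1]{BDIKP25}, where it is suggested that Kirwan's blow-ups might give the best possible answer in this generality.

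We show that there is a closed formula with no symmetry hypothesis. Only one change is needed: the free module of rank one over the cohomology of a classifying space, which occurs in all the theorems above, must be replaced by a fractional ideal. Our proof does not use the symmetric case. It computes the multiplicity of each support in Kinjo's decomposition theorem \cite{Kin24} as a space of classes supported on the nullcone of a slice.

\subsection{Main results}

\subsubsection{Parabolic induction}\label{sss:induction}
Let $G$ be a connected reductive group, with maximal torus $T$ and Weyl group $W$, and let $V$ be any finite-dimensional representation of $G$. For a torus $A$, we put $S_A\coloneqq\HO^*(\pt/A)$. For a representation $E$ of $A$, we let $e(E)\in S_A$ be the product of its weights.

We mostly follow the notation of \cite{Hen24a}. A cocharacter $\lambda\in X_*(T)$ has a fixed subspace $V^\lambda$ and a centraliser $G^\lambda$ with Weyl group $W^\lambda$. Parabolic induction is the map
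\begin{equation}\label{eq:shuffle}
\Ind_\lambda\colon\HO^*(V^\lambda/G^\lambda)=S_T^{W^\lambda}\to\HO^*(V/G)=S_T^W,\qquad
f\mapsto\sum_{w\in W/W^\lambda}w(fk_\lambda),\qquad k_\lambda\coloneqq\frac{e(V^{\lambda<0})}{e(\Fg^{\lambda<0})},
\end{equation}
see \cite[\S2.5]{Hen24a}. We write $\mu\preceq\lambda$ if $V^\mu\subseteq V^\lambda$ and $\Fg^\mu\subseteq\Fg^\lambda$, and $\mu\sim\lambda$ if both inclusions are equalities. The set $\SP_V\coloneqq X_*(T)/\!\sim$ is finite. The classes of $\lambda$ in $\SP_V$ and $\SP_V/W$ are $\overline\lambda$ and $\widetilde\lambda$, and $W_\lambda\subseteq W$ is the stabiliser of $\overline\lambda$.

Let $A_\lambda$ be the largest subtorus of $T$ acting trivially on $V^\lambda\oplus\Fg^\lambda$ (it is $G_\lambda^\circ$ in \cite{Hen24a}), and let $\overline G{}^\lambda\coloneqq G^\lambda/A_\lambda$. We call $\lambda$ \emph{stable} if some closed $\overline G{}^\lambda$-orbit in $V^\lambda$, or equivalently a general one, has finite stabiliser. Any $\mu\sim\lambda$ is a cocharacter of $A_\lambda$, so no factor of $k_\mu$ restricts to zero on $A_\lambda$.

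\begin{definition}
The \emph{ideal of kernels} of $\lambda$ is the graded $W_\lambda$-stable fractional ideal
\[
\CK_\lambda\coloneqq\sum_{\mu\sim\lambda}S_{A_\lambda}\cdot k_\mu|_{A_\lambda}\ \subseteq\ \Frac(S_{A_\lambda}).
\]
A \emph{splitting} $\sigma$ of $\CK_\lambda$ consists of finitely many cocharacters $\mu_i\sim\lambda$ and $\Q$-linear maps $\sigma_i\colon\CK_\lambda\to S_{A_\lambda}$, homogeneous of degree $-\deg k_{\mu_i}$, such that $k=\sum_i\sigma_i(k)\,k_{\mu_i}|_{A_\lambda}$ for all $k\in\CK_\lambda$.
\end{definition}

A splitting is a section of a surjection of graded vector spaces, so splittings exist. We fix a $W$-invariant inner product on $X_*(T)_\Q$. Orthogonal projection then embeds $S_{A_\lambda}$ in $S_T^{W^\lambda}$, and we obtain a map of degree zero
\[
\Ind^\sigma_\lambda\colon\HO^*(V^\lambda/\overline G{}^\lambda)\otimes\CK_\lambda\to\HO^*(V/G),\qquad a\otimes k\mapsto\sum_i\Ind_{\mu_i}\bigl(a\,\sigma_i(k)\bigr).
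\]

\subsubsection{Cohomological integrality}

\begin{theorem}\label{thm:rep}
Let $V$ be any representation of a connected reductive group $G$. There are finite-dimensional, graded, $W_\lambda$-stable subspaces $\CP_\lambda\subseteq\HO^*(V^\lambda/\overline G{}^\lambda)$, with $W_\lambda$-equivariant isomorphisms
\[
\CP_\lambda\cong\begin{cases}\IH^*(V^\lambda\cms G^\lambda)&\text{if $\lambda$ is stable,}\\0&\text{otherwise,}\end{cases}
\]
such that, for any choice of splittings, the map
\[
\sum_{\widetilde\lambda}\Ind_\lambda^\sigma\colon\bigoplus_{\widetilde\lambda\in\SP_V/W}(\CP_\lambda\otimes\CK_\lambda)^{W_\lambda}\longrightarrow\HO^*(V/G)
\]
is a graded isomorphism. The same spaces $\CP_\mu$, for $\mu\preceq\lambda$, give this isomorphism for the pair $(V^\lambda,G^\lambda)$.
\end{theorem}

Suppose that $V$ is weakly symmetric. Then $k_\mu\in\Q^*k_\lambda$ for $\mu\sim\lambda$, so $\CK_\lambda$ is free of rank one, and $W_\lambda$ acts on $k_\lambda$ by a character $\varepsilon_{V,\lambda}^{-1}$. The summand $(\CP_\lambda\otimes\CK_\lambda)^{W_\lambda}$ becomes the $\varepsilon_{V,\lambda}$-isotypic component of $\CP_\lambda\otimes S_{A_\lambda}$, and we recover \cite[Theorem~1.1]{Hen24a}.

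Let $\CJ_\lambda\subseteq\HO^*(V^\lambda/\overline G{}^\lambda)$ be the sum of the images of the inductions of the pair $(V^\lambda,\overline G{}^\lambda)$ along all nontrivial cocharacters. The BPS space of \cite[\S4.2]{Hen24a} is by definition a complement of $\CJ_\lambda$, so it is canonically isomorphic to the quotient by $\CJ_\lambda$.

\begin{corollary}[Strong integrality conjecture]\label{cor:strong}
Let $V$ be weakly symmetric. Then $\HO^*(V^\lambda/\overline G{}^\lambda)/\CJ_\lambda$ is canonically isomorphic to $\IH^*(V^\lambda\cms G^\lambda)$ if $\lambda$ is stable, and is zero otherwise.
\end{corollary}

For general $V$, the ideal $\CK_\lambda$ need not be free, and the quotient by $\CJ_\lambda$ can be strictly smaller than the intersection cohomology (\S\ref{ss:torus}).

\subsubsection{Smooth stacks}
Theorem~\ref{thm:rep} follows from a statement about sheaves. A \emph{face} $\alpha$ of a stack $\FX$ consists of a torus $A$ and a connected component $\FX_\alpha$ of $\Map(\pt/A,\FX)$ parametrising embeddings of $A$ into automorphism groups. It is \emph{stable} if $A$ is the neutral component of the automorphism group of some closed point of $\FX_\alpha$. A face has an automorphism group $\Aut(\alpha)\subseteq\Aut(A)$ and an ideal of kernels $\CK_\alpha\subseteq\Frac(S_A)$, see \S\ref{sec:induction}.

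\begin{theorem}\label{thm:stack}
Let $\FX$ be a smooth algebraic stack of finite type over $\C$, with affine diagonal and a good moduli space $\pi\colon\FX\to X$. Then $\FX$ has finitely many stable faces up to isomorphism, and their automorphism groups are finite. Parabolic induction gives an isomorphism
\[
\bigoplus_{\alpha\ \mathrm{stable}}\bigl(g_{\alpha*}\IC_{X_\alpha}\otimes\CK_\alpha\bigr)^{\Aut(\alpha)}\xrightarrow{\ \sim\ }\pi_*\Q_\FX ,
\]
where the sum is over isomorphism classes and $g_\alpha\colon X_\alpha\to X$ is the finite map from the good moduli space of $\FX_\alpha$. The induced isomorphism on perverse cohomology does not depend on the splittings or on the other auxiliary choices.
\end{theorem}

For the almost symmetric stacks of \cite{HK25}, all the kernels of a face agree up to sign. Then $\CK_\alpha$ is a shift of $S_A$ twisted by a sign character, and we recover the decomposition of \cite[Theorem~1.3]{HK25}.

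\subsubsection{Vanishing bound and abelianisation}
In our grading, \cite[Proposition~1.5]{Hen24a} says that $\CP_\lambda^k=0$ for $k>\dim V^\lambda$ when $V$ is weakly symmetric. Theorem~\ref{thm:rep} gives the optimal bound, for all $V$.

\begin{proposition}\label{prop:bound}
Let $n_\lambda\coloneqq\dim V^\lambda-\dim\overline G{}^\lambda$. If $\CP_\lambda^k\neq0$, then $k$ is even, and either $0\leq k<n_\lambda$ or $k=n_\lambda=0$. For each value of $n_\lambda\geq0$, the largest degree allowed is attained by some representation.
\end{proposition}

Comparing the decompositions for $G$ and for $T$, we express $\IH^*(V\cms G)$ in terms of the toric variety $V\cms T$. Such formulas are classical for quotients without strictly semistable points \cite{ES89,Bri91,Mar00}.

\begin{theorem}\label{thm:ab}
Let $V$ be any representation of a connected reductive group $G$ having a closed orbit with finite stabiliser. For all $k$, we have
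\[
\IH^k(V\cms G)\cong\IH^{k+\dim G/T}(V\cms T)^{\sgn},
\]
where the right-hand side is the isotypic component of the sign character of $W$.
\end{theorem}

\subsection{Notations and conventions}
\begin{itemize}
\item We work over $\C$, with rational coefficients. The group $G$ is always connected. Other reductive groups may be disconnected.
\item Gradings are not shifted. A character has degree $2$ in $S_A$. The complex $\IC_Y$ restricts to the constant sheaf in degree $0$ on the smooth locus of $Y$.
\item If $\nu$ is a cocharacter, $E^{\nu<0}$ is the sum of the weight spaces of $E$ on which $\nu$ is negative, and similarly for $E^{\nu>0}$ and $E^{\nu\geq0}$.
\item An isomorphism of tori $\phi\colon A\to B$ induces $\phi_*\coloneqq(\phi^{-1})^*\colon\Frac(S_A)\to\Frac(S_B)$.
\item A \emph{general} point is taken in a dense open subset, and a \emph{very general} point in a countable intersection of such subsets.
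\end{itemize}

\section{Parabolic induction for smooth stacks}\label{sec:induction}

Let $\pi\colon\FX\to X$ be as in Theorem~\ref{thm:stack}. We may assume that $\FX$ is connected. Faces and their inductions come from \cite{BHIK25,BDIKP25}. We set them up in the form that we need.

\subsection{Slices}\label{ss:slices}
For a point $z\in X$, we always denote by $x$ the closed point of $\FX$ above $z$, by $H$ its reductive automorphism group, with Lie algebra $\Fh$, and by $N$ its tangent space. We choose a maximal torus $T_H\subseteq H$ and let $W_H$ be the image of its normaliser in $\Aut(T_H)$. Thus $\HO^*(\pt/H)=S_{T_H}^{W_H}$.

By the slice theorem (\cite{Lun73}, \cite[Theorems~1.2 and 4.12]{AHR20}), there are a pointed affine scheme $(U,u)$, \'etale maps from $(U,u)$ to $(X,z)$ and to $(N\cms H,0)$, and an isomorphism over $U$
\begin{equation}\label{eq:slice}
\FX\times_XU\cong(N/H)\times_{N\cms H}U .
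\end{equation}

\begin{lemma}\label{lem:stalk}
Restriction to $x$ is an isomorphism $\CH^*(\pi_*\Q_\FX)_z\cong\HO^*(\pt/H)$. For $\FX=N/H$, the map from global cohomology to the stalk at $0$ is an isomorphism.
\end{lemma}
\begin{proof}
By \eqref{eq:slice}, we may assume that $\FX=N/H$ and $z=0$. The vertex of the cone $N\cms H$ has a basis of analytic neighbourhoods stable under scaling by $[0,1]$. Their preimages in $N$ contract $H$-equivariantly to $0$.
\end{proof}

We partition $X$ into \emph{strata} according to the isomorphism class of $H$. A proper closed subgroup of $H$ is never isomorphic to $H$. Hence, in \eqref{eq:slice}, the stratum of $z$ corresponds to $N^H\subseteq N\cms H$. In particular, it is locally closed, and smooth of dimension $\dim N^H$ at $z$. There are finitely many strata, because the stabilisers of closed orbits in a representation fall into finitely many conjugacy classes \cite{Lun73}.

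\subsection{Faces}
Let $A$ be a torus and $\Theta\coloneqq\mathbf A^1/\Gm$. We use the following facts from \cite[\S1]{HL14}. The stacks $\Map(\pt/A,\FX)$ and $\Map(\Theta,\FX)$ are algebraic and locally of finite type. Their formation commutes with base change along $U\to X$. For a linear quotient,
\begin{equation}\label{eq:grad}
\Map(\pt/A,N/H)=\bigsqcup_{[\phi\colon A\to H]}N^\phi/H^\phi,\qquad
\Map(\Theta,N/H)=\bigsqcup_{[\nu\colon\Gm\to H]}N^{\nu\geq0}/P_\nu .
\end{equation}
The unions are over conjugacy classes, $H^\phi$ is the centraliser of $\phi$, and $P_\nu$ is the parabolic subgroup of $\nu$.

A point of $\Map(\pt/A,\FX)$ is a pair $(y,\phi\colon A\to\Aut(y))$. By \eqref{eq:grad}, the kernel of $\phi$ is locally constant. A \emph{face} is a pair $\alpha=(A,\FX_\alpha)$, where $\FX_\alpha$ is a connected component on which $\phi$ is injective. An isomorphism of tori $\gamma\colon A\to B$ acts by $(y,\phi)\mapsto(y,\phi\gamma^{-1})$. This defines isomorphisms of faces, and the group $\Aut(\alpha)\subseteq\Aut(A)$.

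\begin{lemma}\label{lem:face}
The stack $\FX_\alpha$ is smooth, irreducible and of finite type, with affine diagonal. It has a good moduli space $\pi_\alpha\colon\FX_\alpha\to X_\alpha$, and the induced map $g_\alpha\colon X_\alpha\to X$ is finite. The fibre $g_\alpha^{-1}(z)$ is the set of conjugacy classes of $\phi\colon A\to H$ such that $(x,\phi)\in\FX_\alpha$. After shrinking $U$, \eqref{eq:slice} identifies $\FX_\alpha\times_XU$ with the base change of $\bigsqcup_{[\phi]\in g_\alpha^{-1}(z)}N^\phi/H^\phi$.
\end{lemma}
\begin{proof}
By \eqref{eq:slice} and \eqref{eq:grad}, $\FX_\alpha$ is smooth, and hence irreducible. The map $\FX_\alpha\times_XU\to\FX_\alpha$ is \'etale with finite fibres. Each connected component of its source has open image, so it contains a point above the generic point. There are therefore finitely many components, and each is a component of the base change of some $N^\phi/H^\phi$.

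The map $N^\phi/H^\phi\to N/H$ is affine and of finite type. The map $N^\phi\cms H^\phi\to N\cms H$ is finite, by \cite[Lemma~2.2]{Hen24a} applied to $H^\circ$ and a general cocharacter of $A$. By descent, $\FX_\alpha\to\FX$ is affine and of finite type. So $\FX_\alpha$ has a good moduli space \cite[Lemma~4.14]{Alp13}, and $g_\alpha$ is finite.

The preimage of $0$ in $N^\phi\cms H^\phi$ is finite and stable under scaling, so it is a single point. This describes $g_\alpha^{-1}(z)$. Finally, for the finitely many $\phi$ involved, we remove from $U$ the images of those components of $(N^\phi\cms H^\phi)\times_{N\cms H}U$ which have no point above $u$.
\end{proof}

\subsection{The induction diagram}
At a closed point $(x,\phi)$ of $\FX_\alpha$, the spaces $\Fh$ and $N$ are representations of $A$. They are the cohomology groups of the fibre of the tangent complex of $\FX$. On each of finitely many slices, the pullback of this complex to $\FX_\alpha$ is a two-term complex of $A$-equivariant vector bundles. Hence the virtual representation $N-\Fh$ of $A$ does not depend on the point, and only finitely many weights occur in the various $N\oplus\Fh$.

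We call $\mu\in X_*(A)$ \emph{regular} if it pairs nontrivially with all the nonzero weights which occur. For such $\mu$, we put
\[
k_{\alpha,\mu}\coloneqq\frac{e(N^{\mu<0})}{e(\Fh^{\mu<0})},\qquad c_\mu\coloneqq\dim N^{\mu<0}-\dim\Fh^{\mu<0},\qquad
\CK_\alpha\coloneqq\sum_{\mu\text{ regular}}S_A\,k_{\alpha,\mu}.
\]
The fractional ideal $\CK_\alpha$ is graded, finitely generated and $\Aut(\alpha)$-stable. Its splittings are defined as in \S\ref{sss:induction}, using regular cocharacters.

A regular $\mu$ gives a map $\FX_\alpha\to\Map(\pt/\Gm,\FX)$. We form the diagram
\[
\FX_\alpha\xleftarrow{\ q\ }\FX_\alpha\times_{\Map(\pt/\Gm,\FX)}\Map(\Theta,\FX)\xrightarrow{\ p\ }\FX ,
\]
where $p$ is evaluation at $1\in\Theta$. Maps from $\Theta$ to an algebraic space are constant, so $\pi p=g_\alpha\pi_\alpha q$. In a slice, the diagram is the union over $[\phi]\in g_\alpha^{-1}(z)$ of the diagrams
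\begin{equation}\label{eq:local}
N^\phi/H^\phi\longleftarrow N^{\nu\geq0}/P\longrightarrow N/H .
\end{equation}
Here $\nu=\phi\mu$, and $P$ is the preimage of $H^\phi$ under $P_\nu\to H^\nu$. By regularity, $N^\nu=N^\phi$ and $P$ has finite index in $P_\nu$. So $p$ is proper and representable, and its source is smooth of dimension $\dim\FX-c_\mu$. Pullback by $q$ followed by the Gysin map of $p$ defines
\[
\Ind_{\alpha,\mu}\colon g_{\alpha*}\pi_{\alpha*}\Q_{\FX_\alpha}[-2c_\mu]\longrightarrow\pi_*\Q_\FX .
\]

\subsection{Explicit formula for the parabolic induction}
Let $N$ be any representation of a reductive group $H$. We call $\nu\in X_*(T_H)$ \emph{generic} if it pairs nontrivially with every nonzero weight of $N\oplus\Fh$. We put
\[
k_\nu\coloneqq\frac{e(N^{\nu<0})}{e(\Fh^{\nu<0})},\qquad\CK(N,H)\coloneqq\sum_{\nu\text{ generic}}S_{T_H}k_\nu .
\]
This fractional ideal is $W_H$-stable, since $wk_\nu=k_{w\nu}$.

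\begin{lemma}\label{lem:formula}
Let $\phi$ be the inclusion of $T_H$ and let $\nu$ be generic. The map on cohomology defined by \eqref{eq:local} is
\[
S_{T_H}\to S_{T_H}^{W_H},\qquad f\mapsto\sum_{w\in W_H}w(fk_\nu).
\]
Consequently, if a point of $g_\alpha^{-1}(z)$ is represented by an isomorphism $\phi\colon A\to T_H$, the corresponding component of the stalk of $\Ind_{\alpha,\mu}$ at $z$ is $f\mapsto\sum_{w\in W_H}w\phi_*(fk_{\alpha,\mu})$, for $f\in S_A$.
\end{lemma}
\begin{proof}
The neutral component of $H^\phi$ is the central torus $T_H$, so $\HO^*(\pt/H^\phi)=S_{T_H}$. The map $p$ is induced by $H\times^PN^{\nu\geq0}\hookrightarrow H/P\times N\to N$. The $T_H$-fixed points of $H/P$ are permuted simply transitively by $W_H$. At the base point, the tangent space of $H/P$ is $\Fh^{\nu<0}$ and the normal space of the subbundle is $N^{\nu<0}$. The formula is then the localisation formula in equivariant cohomology.

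The morphism $\Ind_{\alpha,\mu}$ commutes with \'etale base change on $X$, so the last claim follows from Lemmas~\ref{lem:stalk} and~\ref{lem:face}.
\end{proof}

\section{Classes supported on the nullcone}

We first record a standard consequence of Deligne's theory of weights.

\begin{lemma}\label{lem:deligne}
Let $f\colon Z\to Y$ be a proper map of smooth varieties, with $Z$ possibly disconnected. If $\HO^k(Y)$ is pure of weight $k$, then the kernel of $\HO^k(Y)\to\HO^k(Y\smallsetminus f(Z))$ is the degree $k$ part of the image of the Gysin map $f_*$.
\end{lemma}
\begin{proof}
For $Y$ proper, this is \cite[Corollaire~8.2.8]{Del74}. In general, extend $f$ to a map $\overline f\colon\overline Z\to\overline Y$ of smooth compactifications. As $f$ is proper, $\overline f{}^{-1}(Y)=Z$. Let $D$ be a resolution of $\overline Y\smallsetminus Y$. By purity, a class in the kernel extends to $\overline Y$ \cite[Corollaire~3.2.17]{Del71}. By the proper case, the extension is the Gysin image of a class on $\overline Z\sqcup D$. Restricting to $Y$ kills the contribution of $D$. The opposite inclusion is clear.
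\end{proof}

The next statement is a variant of the description of the relations in the cohomology of a semistable locus \cite{ES89,Bri91}.

\begin{proposition}\label{prop:null}
Let $N$ be any representation of a reductive group $H$, and let $\CN\subseteq N$ be the nullcone. The image of
\[
\HO^*_H(N,N\smallsetminus\CN)\longrightarrow\HO^*_H(N)=S_{T_H}^{W_H}
\]
is $\CK(N,H)^{W_H}$ if $N^{T_H}=0$, and is zero otherwise.
\end{proposition}
\begin{proof}
By the Hilbert--Mumford criterion, $\CN$ is the union of the sets $H\cdot N^{\nu>0}$ for $\nu\in X_*(T_H)$. A small perturbation of $\nu$ can only enlarge $N^{\nu>0}$, so it suffices to take one generic $\nu$ in each chamber. With $P$ as in Lemma~\ref{lem:formula}, we obtain a proper equivariant map
\[
\bigsqcup_\nu H\times^PN^{\nu>0}\longrightarrow N
\]
with smooth source and image $\CN$.

Let $E$ be an open subset of a representation of $H$, with free action, quasi-projective quotient, and complement of large codimension. In any given degree $k$, the cohomology of $N\times^HE$ is then $\HO^k(\pt/H)$, which is pure of weight $k$ \cite[Th\'eor\`eme~9.1.1]{Del74}. By Lemma~\ref{lem:deligne}, the image that we seek is the sum of the images of the Gysin maps of $N^{\nu>0}/P\to N/H$.

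The Gysin map of $N^{\nu>0}/P\hookrightarrow N^{\nu\geq0}/P$ is multiplication by $e(N^{T_H})$. This class is $0$ if $N^{T_H}\neq0$, and $1$ otherwise. In the second case, Lemma~\ref{lem:formula} shows that the sum of the images is $\{\sum_{w\in W_H}w(k):k\in\CK(N,H)\}=\CK(N,H)^{W_H}$.
\end{proof}

\section{Cohomological integrality for smooth stacks and representations}

\subsection{Multiplicity spaces}
We call a complex on $X$ \emph{semisimple} if it is bounded below and is a direct sum of shifts of simple perverse sheaves, finitely many in each perverse degree. By Kinjo's decomposition theorem \cite[Theorems~1.1 and 5.1]{Kin24}, the complex $\pi_*\Q_\FX$ is semisimple for every stack as in Theorem~\ref{thm:stack}.

Let $i\colon Z\hookrightarrow X$ be an irreducible closed subspace and $z\in Z$. For a complex $\CF$ on $X$, we put
\[
M_{Z,z}(\CF)\coloneqq\operatorname{im}\bigl(\CH^*(i^!\CF)_z\to\CH^*(\CF)_z\bigr).
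\]
This space detects the summands with support $Z$. The principle is familiar from the intersection forms of \cite{dCM05}.

\begin{lemma}\label{lem:criterion}
Let $\Psi\colon\CF\to\CF'$ be a morphism of semisimple complexes. The maps $M_{Z,z}(\Psi)$, for all $Z$ and very general $z\in Z$, determine the map induced by $\Psi$ on perverse cohomology. If they are all bijective, then $\Psi$ is an isomorphism.
\end{lemma}
\begin{proof}
Let $\mathcal G$ be a simple perverse sheaf with support $Z'$, and let $z\in Z$ be general. If $Z\not\subseteq Z'$, then $\mathcal G_z=0$. If $Z\subsetneq Z'$, then $\CH^k(\mathcal G)_z=0$ for $k\geq-\dim Z$, while $\CH^k(i^!\mathcal G)_z=0$ for $k\leq-\dim Z$. In both cases $M_{Z,z}(\mathcal G)=0$. If $Z=Z'$, then $M_{Z,z}(\mathcal G)$ is the whole stalk, namely the fibre of the local system defining $\mathcal G$, in degree $-\dim Z$.

There are countably many summands. So for very general $z$, the degree $k$ part of $M_{Z,z}(\Psi)$ is the map on fibres induced by the component of ${}^p\CH^{k+\dim Z}(\Psi)$ between summands with support $Z$. This map on fibres determines the component, and is bijective exactly when the component is invertible. There are no nonzero maps between simple perverse sheaves with different supports, and the lemma follows.
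\end{proof}

Near a general point $z$, the space $Z$ is smooth and is contained in the stratum of $z$. By \S\ref{ss:slices}, we then have
\begin{equation}\label{eq:dim}
\dim Z\leq\dim N^H\leq\dim N^{T_H}.
\end{equation}

\begin{proposition}\label{prop:mult}
Let $z\in Z$ be general. The subspace $M_{Z,z}(\pi_*\Q_\FX)$ of $S_{T_H}^{W_H}$ is $\CK(N,H)^{W_H}$ if $\dim Z=\dim N^{T_H}$, and is zero otherwise.
\end{proposition}
\begin{proof}
Write $N=N^H\oplus N'$ as a representation of $H$. Analytically near $z$, the space $X$ is $N^H\times(N'\cms H)$, and $\pi_*\Q_\FX$ is $\Q\boxtimes\pi'_*\Q$, where $\pi'\colon N'/H\to N'\cms H$. The subspace $Z$ is $Y\times\{0\}$ for a smooth germ $j\colon Y\hookrightarrow N^H$. The map defining $M_{Z,z}$ is therefore the tensor product of
\[
\CH^*(j^!\Q)_0\to\Q\qquad\text{and}\qquad\HO_H^*(N',N'\smallsetminus\CN')\to\HO_H^*(N'),
\]
where $\CN'$ is the nullcone of $N'$. The first map is bijective if $\dim Z=\dim N^H$, and otherwise vanishes for degree reasons. By Proposition~\ref{prop:null}, the second has image $\CK(N',H)^{W_H}=\CK(N,H)^{W_H}$ if $N^H=N^{T_H}$, and otherwise vanishes.
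\end{proof}

\subsection{Stable faces and Weyl groups}\label{ss:stable}
The automorphism group of a closed point $(x,\phi)$ of $\FX_\alpha$ is $H^\phi$. Its neutral component is $\phi(A)$ exactly when $\phi(A)$ is a maximal torus of $H$. We then call the corresponding point of $X_\alpha$ \emph{stable}. At such a point, $H^\phi$ acts on $N^\phi$ through the finite group $H^\phi/\phi(A)$. By Lemma~\ref{lem:face}, all nearby points are stable, and
\begin{equation}\label{eq:dimface}
\dim X_\alpha=\dim N^{T_H}.
\end{equation}
So the stable points of a stable face form a dense open subset of $X_\alpha$. We put $Z_\alpha\coloneqq g_\alpha(X_\alpha)$. Since $g_\alpha$ is finite, the whole fibre above a general point of $Z_\alpha$ lies in any prescribed dense open subset of $X_\alpha$.

\begin{proposition}\label{prop:faces}
Let $Z\subseteq X$ be closed and irreducible, and let $z\in Z$ be general.
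\begin{enumerate}
\item We have $\dim Z=\dim N^{T_H}$ if and only if $Z=Z_\alpha$ for a stable face $\alpha$. This face is unique up to isomorphism.
\item In this case, let $\Phi$ be the set of isomorphisms $\phi\colon A\to T_H$ with $(x,\phi)\in\FX_\alpha$. Then $\Phi$ is a torsor under $\Aut(\alpha)$, we have $g_\alpha^{-1}(z)=W_H\backslash\Phi$, and $\phi_*\CK_\alpha=\CK(N,H)$ for all $\phi\in\Phi$.
\end{enumerate}
In particular, there are finitely many stable faces up to isomorphism, and their automorphism groups are finite.
\end{proposition}
\begin{proof}
If $Z=Z_\alpha$ with $\alpha$ stable, then $\dim Z=\dim N^{T_H}$ by \eqref{eq:dimface}. Conversely, assume this equality, and let $\alpha$ be the face containing $(x,T_H\hookrightarrow H)$. It is stable. Since $N^H\subseteq N^{T_H}$, Lemma~\ref{lem:face} shows that $Z_\alpha$ contains the stratum of $z$ near $z$. Thus $Z\subseteq Z_\alpha$, and \eqref{eq:dimface} gives equality.

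Now let $Z=Z_\alpha$. All the points of $g_\alpha^{-1}(z)$ are stable. By the conjugacy of maximal tori, each is represented by some $\phi\in\Phi$. Two elements of $\Phi$ are $H$-conjugate exactly when they differ by $W_H$. So $g_\alpha^{-1}(z)=W_H\backslash\Phi$, and $\Phi$ is finite and nonempty.

Let $\beta=(B,\FX_\beta)$ be a stable face with $Z_\beta=Z$, and take $z$ general for both faces. There is an isomorphism $\psi\colon B\to T_H$ with $(x,\psi)\in\FX_\beta$. For $\phi\in\Phi$, the isomorphism $\psi^{-1}\phi$ sends $(x,\phi)$ to $(x,\psi)$, and hence sends the connected component $\FX_\alpha$ to $\FX_\beta$. This proves uniqueness. The same argument with $\beta=\alpha$ shows that the free action of $\Aut(\alpha)$ on $\Phi$ is transitive.

If $\mu$ is regular, then $\phi\mu$ is generic and $\phi_*k_{\alpha,\mu}=k_{\phi\mu}$. Every chamber of generic cocharacters contains some $\phi\mu$ with $\mu$ regular. Hence $\phi_*\CK_\alpha=\CK(N,H)$.

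Finally, \eqref{eq:dim} shows that $Z_\alpha$ is the closure of a component of a stratum, and there are finitely many of these.
\end{proof}

\subsection{Proof of the cohomological integrality theorem for stacks}\label{ss:proof}
Let $\alpha$ be a stable face. At a stable point, restriction along $\phi$ identifies the stalk $\HO^*(\pt/H^\phi)$ of $\pi_{\alpha*}\Q$ with $S_A$. These identifications trivialise the cohomology sheaves over the stable locus. Indeed, in a slice, each class of $\HO^*(\pt/H^\phi)$ gives a section whose germs all correspond to the same element of $S_A$.

The complex $\pi_{\alpha*}\Q$ is semisimple, so the sum of its summands with full support is $\IC_{X_\alpha}\otimes S_A$. There is therefore a morphism
\[
s_\alpha\colon\IC_{X_\alpha}\otimes S_A\longrightarrow\pi_{\alpha*}\Q_{\FX_\alpha}
\]
which is the identity of $S_A$ on general stalks. We call any such morphism \emph{normalised}. We choose a normalised $s_\alpha$ and a splitting $(\mu_i,\sigma_i)_i$ of $\CK_\alpha$, and we put
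\[
\Psi_\alpha\coloneqq\sum_i\Ind_{\alpha,\mu_i}\circ g_{\alpha*}s_\alpha[-2c_{\mu_i}]\circ(\mathrm{id}\otimes\sigma_i)\colon\ g_{\alpha*}\IC_{X_\alpha}\otimes\CK_\alpha\longrightarrow\pi_*\Q_\FX .
\]
The finite group $\Aut(\alpha)$ acts on $X_\alpha$ over $X$, and on $\CK_\alpha$. Let $\CF_\alpha$ be the invariant direct summand of the source of $\Psi_\alpha$. We obtain a morphism $\Psi\colon\bigoplus_\alpha\CF_\alpha\to\pi_*\Q_\FX$. The choices are not required to be equivariant.

\begin{proof}[Proof of Theorem~\ref{thm:stack}]
The finiteness statements are in Proposition~\ref{prop:faces}. Since $g_\alpha$ is finite and $X_\alpha$ is irreducible, $\CF_\alpha$ is semisimple and all its summands have support $Z_\alpha$. We apply Lemma~\ref{lem:criterion} to $\Psi$. Let $Z\subseteq X$ be closed and irreducible, and let $z\in Z$ be very general.

If $Z$ is none of the $Z_\alpha$, then $M_{Z,z}$ vanishes on the source. It also vanishes on the target, by Propositions~\ref{prop:mult} and~\ref{prop:faces}.

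Suppose that $Z=Z_\alpha$. By the same propositions, $M_{Z,z}(\Psi)$ is the map
\[
\CH^*(\CF_\alpha)_z\longrightarrow\CK(N,H)^{W_H}
\]
induced by the stalk of $\Psi_\alpha$. The stalk of $g_{\alpha*}\IC_{X_\alpha}\otimes\CK_\alpha$ is the space of functions $\xi\colon W_H\backslash\Phi\to\CK_\alpha$. By Lemma~\ref{lem:formula} and the normalisation of $s_\alpha$,
\[
\Psi_\alpha(\xi)=\sum_{[\phi]\in W_H\backslash\Phi}\ \sum_{w\in W_H}w\phi_*\Bigl(\sum_i\sigma_i(\xi[\phi])\,k_{\alpha,\mu_i}\Bigr)=\sum_{\phi\in\Phi}\phi_*(\xi[\phi]).
\]
The function $\xi$ is invariant if and only if $\xi[\phi\gamma^{-1}]=\gamma_*\xi[\phi]$ for all $\phi\in\Phi$ and $\gamma\in\Aut(\alpha)$. As $\Phi$ is a torsor, this means that $v\coloneqq\phi_*(\xi[\phi])$ does not depend on $\phi$. Replacing $\phi$ by $w\phi$ then shows that $v\in\CK(N,H)^{W_H}$. Conversely, each $v\in\CK(N,H)^{W_H}$ comes from exactly one invariant function, namely $\xi[\phi]=\phi_*^{-1}v$.

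Under this identification, $M_{Z,z}(\Psi)$ is multiplication by $\#\Aut(\alpha)$. It is bijective and independent of the choices, which proves the theorem.
\end{proof}

\begin{remark}
Kinjo's theorem holds for mixed Hodge modules, so $s_\alpha$ and $\Psi$ can be defined in that category, with degree $2j$ elements of $\CK_\alpha$ of type $(j,j)$. The lift of $\Psi$ is invertible because the forgetful functor is conservative. Moreover, $\pi_*$ commutes with vanishing cycles \cite[Appendix~A]{Kin24}. For any function $f$ on $X$, we thus obtain
\[
\pi_*\varphi_{f\pi}\Q_\FX\cong\bigoplus_\alpha\bigl(g_{\alpha*}\varphi_{fg_\alpha}\IC_{X_\alpha}\otimes\CK_\alpha\bigr)^{\Aut(\alpha)}.
\]
We do not treat $(-1)$-shifted symplectic stacks which are not global critical loci.
\end{remark}

\subsection{Proof of the cohomological integrality theorem for representations}\label{ss:rep}

\begin{proof}[Proof of Theorem~\ref{thm:rep}]
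Let $\FX=V/G$. Two homomorphisms from a torus to $T$ are $G$-conjugate if and only if they are $W$-conjugate. By \eqref{eq:grad}, isomorphism classes of faces are therefore $W$-orbits of subtori $A\subseteq T$, with $\FX_\alpha=V^\lambda/G^\lambda$ for a general $\lambda\in X_*(A)$. We have $A\subseteq A_\lambda$, and $A_\lambda$ fixes every point of $V^\lambda$. So the face is stable exactly when $A=A_\lambda$ and $\lambda$ is stable. In this case $\Aut(\alpha)=W_\lambda/W^\lambda$, the regular cocharacters are the $\mu\sim\lambda$, and $\CK_\alpha=\CK_\lambda$. On global cohomology, $\Ind_{\alpha,\mu}$ is the map $\Ind_\mu$ of \eqref{eq:shuffle}.

Let $\lambda$ be stable, and let $\overline\pi_\lambda\colon V^\lambda/\overline G{}^\lambda\to V^\lambda\cms G^\lambda$ be the good moduli space. The face of $V^\lambda/\overline G{}^\lambda$ with trivial torus is stable. By \S\ref{ss:proof}, there is a morphism
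\[
\overline s_\lambda\colon\IC_{V^\lambda\cms G^\lambda}\longrightarrow\overline\pi_{\lambda*}\Q
\]
which is generically the identity. After averaging, it is $W_\lambda$-equivariant, and we transport it along the $W$-orbit of $\overline\lambda$. It is a split monomorphism, because its composite with the projection to the summand of full support is a nonzero endomorphism of a simple object. We define $\CP_\lambda$ as the image of $\overline s_\lambda$ on global cohomology. We put $\CP_\lambda=0$ if $\lambda$ is not stable.

Compose $\overline s_\lambda$ with the pullback $\overline\pi_{\lambda*}\Q\to\pi_{\alpha*}\Q$ and with cup product by $S_{A_\lambda}\subseteq\HO^*(V^\lambda/G^\lambda)$. This inclusion is a section of the restriction to $A_\lambda$, so we obtain a normalised morphism $s_\alpha$. With this choice, $\Psi_\alpha$ induces $\Ind_\lambda^\sigma$ on global cohomology. The isomorphism now follows from Theorem~\ref{thm:stack}. The same morphisms $\overline s_\mu$, for $\mu\preceq\lambda$, can be used for the pair $(V^\lambda,G^\lambda)$, which gives the last claim.
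\end{proof}

\subsection{The BPS subspaces of weakly symmetric representations}

\begin{proof}[Proof of Corollary~\ref{cor:strong}]
The pair $(V^\lambda,\overline G{}^\lambda)$ is again weakly symmetric. We may therefore assume that $\lambda=0$ and that $A_0$ is trivial. Put $d_\mu\coloneqq\dim V^\mu-\dim G^\mu$. Weak symmetry gives $\deg k_\mu=d_0-d_\mu$. For stable $\mu$, we have $\dim V^\mu\cms G^\mu=d_\mu+\dim A_\mu$. The summand of $\pi_*\Q$ indexed by $\widetilde\mu$ thus lies in perverse degrees at least $d_0+\dim A_\mu$, which exceeds $d_0$ for $\mu\neq0$.

If $0$ is stable, then $\IC_{V\cms G}$ lies in perverse degree $d_0$, and it has no nonzero map to the other summands. So $\overline s_0$ is unique, and the isomorphism $\IH^*(V\cms G)\cong\CP_0$ is canonical. It remains to prove, whether or not $0$ is stable, that $\HO^*(V/G)=\CP_0\oplus\CJ_0$.

Let $I_\mu\coloneqq\Ind_\mu(\CP_\mu\otimes S_{A_\mu})$. The kernels of equivalent cocharacters are proportional, so \eqref{eq:shuffle} shows that $I_\mu$ depends only on $\widetilde\mu$. It also shows that $\Ind_\mu(wf)=\varepsilon_{V,\mu}(w)\Ind_\mu(f)$ for $w\in W_\mu$. Hence $I_\mu$ is the image of the $\varepsilon_{V,\mu}$-isotypic component, and Theorem~\ref{thm:rep} reads
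\[
\HO^*(V/G)=\CP_0\oplus I,\qquad I\coloneqq\bigoplus_{\widetilde\mu\neq\widetilde0}I_\mu\subseteq\CJ_0 .
\]

Let $\nu\neq0$, and write $\Ind_{\mu,\nu}$ and $k_{\mu,\nu}$ for the inductions and kernels of $(V^\nu,G^\nu)$. Replacing $\mu$ by $\mu+n\nu$ does not change them. For $n\gg0$, this replacement ensures that $\mu\preceq\nu$ and $k_\mu=k_\nu k_{\mu,\nu}$, so that $\Ind_\nu\circ\Ind_{\mu,\nu}=\Ind_\mu$. By Theorem~\ref{thm:rep} for $(V^\nu,G^\nu)$, the space $\HO^*(V^\nu/G^\nu)$ is spanned by the subspaces $\Ind_{\mu,\nu}(\CP_\mu\otimes S_{A_\mu})$ for such $\mu$. The image of $\Ind_\nu$ therefore lies in $I$. Hence $\CJ_0=I$.
\end{proof}

\section{Vanishing bounds and abelianisation for the BPS spaces}

\begin{proof}[Proof of Proposition~\ref{prop:bound}]
We may assume that $\lambda$ is stable. Odd degrees do not occur, since $\CP_\lambda\subseteq S_T$. The variety $V^\lambda\cms G^\lambda$ is a cone of dimension $n_\lambda$, so its intersection cohomology is the stalk of $\IC$ at the vertex. If $n_\lambda>0$, this stalk vanishes in degrees at least $n_\lambda$. If $n_\lambda=0$, it is $\Q$. Sharpness is shown in \S\ref{ss:gm}.
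\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ab}]
We prove an equivariant statement for arbitrary $V$. Let $\widehat G$ be a reductive group acting on $V$, with neutral component $G$, and let $\widehat W\coloneqq\Norm_{\widehat G}(T)/T$. Let $\Delta_G$ be the product of the positive roots. The graded line $\delta_G\coloneqq\Q\Delta_G^{-1}$ is a representation of $\widehat W$ in degree $-\dim G/T$, on which $W$ acts by the sign. Anti-invariant polynomials are divisible by $\Delta_G$, so $(S_T\otimes\delta_G)^W=S_T^W$.

For $\overline\lambda\in\SP_V$, let $\CQ_\lambda\coloneqq\IH^*(V^\lambda\cms T)$ if $T/A_\lambda$ has a closed orbit with finite stabiliser in $V^\lambda$, and $\CQ_\lambda\coloneqq0$ otherwise. Let $\CK^T_\lambda\subseteq S_{A_\lambda}$ be the ideal generated by the $e(V^{\mu<0})|_{A_\lambda}$ for $\mu\sim\lambda$. We claim that
\begin{equation}\label{eq:claim}
\CP_0\cong(\CQ_0\otimes\delta_G)^W\quad\text{as graded representations of }\widehat W .
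\end{equation}
This implies the theorem. Indeed, under its hypothesis $A_0$ is trivial and $\CP_0\neq0$, which forces $\CQ_0=\IH^*(V\cms T)$.

The torus of a stable face of $V/T$ is cut out by weights of $V$, so it is one of the $A_\lambda$. Theorem~\ref{thm:rep} for $T$ and for $G$ therefore gives
\begin{equation}\label{eq:two}
S_T\cong\bigoplus_{\overline\lambda\in\SP_V}\CQ_\lambda\otimes\CK_\lambda^T,\qquad
S_T^W\cong\Bigl(\bigoplus_{\overline\lambda\in\SP_V}\CP_\lambda\otimes\CK_\lambda\Bigr)^W .
\end{equation}
We choose a $\widehat W$-invariant inner product. We average the morphisms $\overline s_\lambda$ and the splittings over the stabiliser $\widehat W_\lambda$ of $\overline\lambda$, and transport them along $\widehat W$-orbits. Both isomorphisms are then $\widehat W$-equivariant. The second one is the map of Theorem~\ref{thm:rep}, multiplied by $[W:W_\lambda]$ on each summand.

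We prove \eqref{eq:claim} by induction on $\dim T/A_0$. For $\lambda\not\sim0$, the induction hypothesis applies to $\Norm_{\widehat G}(A_\lambda)$ acting on $V^\lambda$. It gives $\CP_\lambda\cong(\CQ_\lambda\otimes\delta_{G^\lambda})^{W^\lambda}$ as representations of $\widehat W_\lambda$. For every $\mu\sim\lambda$, the denominator of $k_\mu$ is $\pm\Delta_G/\Delta_{G^\lambda}$. Hence $\CK_\lambda\otimes\delta_{G^\lambda}\cong\CK^T_\lambda\otimes\delta_G$. As $W^\lambda$ acts trivially on $\CK_\lambda$, we obtain $\widehat W_\lambda$-equivariant isomorphisms
\[
\CP_\lambda\otimes\CK_\lambda\cong(\CQ_\lambda\otimes\CK_\lambda^T\otimes\delta_G)^{W^\lambda}\qquad(\lambda\not\sim0).
\]

Tensor the first isomorphism of \eqref{eq:two} with $\delta_G$ and take $W$-invariants. We now have two decompositions of $S_T^W$ in which the terms with $\lambda\not\sim0$ are isomorphic. All graded pieces are finite-dimensional, so these terms cancel, and we are left with
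\[
\CP_0\otimes S_{A_0}\cong(\CQ_0\otimes\delta_G)^W\otimes S_{A_0}.
\]
The graded character of $S_{A_0}$ is a power series with constant term $1$. Dividing by it proves \eqref{eq:claim}.
\end{proof}

\section{Examples}
Theorem~\ref{thm:rep} computes the series $P(V,G)\coloneqq\sum_j\dim\IH^{2j}(V\cms G)\,q^j$ recursively from the ideals of kernels. We give three examples.

\subsection{$\C^*\curvearrowright\C^{a+b+c}$}\label{ss:gm}
Suppose that $V$ has $a\geq1$ positive weights, $b\geq1$ negative weights and $c$ zero weights, and put $m=\min(a,b)$. For $\lambda\neq0$, we have $\CP_\lambda=\Q$ and $\CK_\lambda=(x^a,x^b)=(x^m)\subseteq\Q[x]$. We recover the classical formula
\[
P(V,\C^*)=1+q+\dots+q^{m-1}.
\]
For $a=b$ and $c\in\{0,1\}$, we have $n_0=2m-1+c$, and the top degree $2m-2$ is the largest even integer below $n_0$. So Proposition~\ref{prop:bound} is sharp.

\subsection{$(\C^*)^2\curvearrowright\C^8$}\label{ss:torus}
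Let $S_T=\Q[x,y]$, and let $V$ have the weights
\[
x,\ x,\ -x,\ -x,\ y,\ y,\ x-y,\ -x-y .
\]
The stable classes are those of $0$, of $\lambda_1=(0,1)$ and of a generic $\lambda_2$. The space $\CP_{\lambda_1}$ has series $1+q$ by \S\ref{ss:gm}, and $\CK_{\lambda_1}=y^2\Q[y]$.

A generic cocharacter is negative on two of the first four weights and on at least one of the last four. Among the last four, $(2,1)$ is negative only on $-x-y$, and $(-2,1)$ only on $x-y$. Hence $\CK_{\lambda_2}=x^2\cdot(x,y)$, and
\[
P(V,T)=\frac1{(1-q)^2}-\frac{q^2(1+q)}{1-q}-\frac{2q^3-q^4}{(1-q)^2}=1+2q+2q^2 .
\]

By Theorem~\ref{thm:stack}, $\CK_{\lambda_2}$ is the multiplicity space of the skyscraper sheaf at the origin in $\pi_*\Q$. Its series $(2q^3-q^4)/(1-q)^2$ is not that of a free $S_T$-module. So the ideals of kernels cannot be replaced by free modules.

Moreover, the ideal $\CJ_0$ contains $k_{-\lambda_1}=y^2$ and $k_{\lambda_1}=y^2-x^2$. The quotient $S_T/\CJ_0$ has dimension at most $4$, whereas $\dim\IH^*(V\cms T)=5$. So weak symmetry cannot be dropped from Corollary~\ref{cor:strong}.

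\subsection{$\mathrm{SL}_3(\C)\curvearrowright\mathrm{Sym}^4\C^3$}
Let $S_T=\Q[x_1,x_2,x_3]/(x_1+x_2+x_3)$. The weights of ternary quartics are $4x_i$, $x_i$, $-2x_i$ and $3x_i+x_j$ for $i\neq j$. This representation is not weakly symmetric. The series of $S_T^W$ is $h=1/\bigl((1-q^2)(1-q^3)\bigr)$. Up to $W$, the stable classes are those of $0$, of $\lambda_1=(0,1,-1)$ and of a generic $\lambda_2$, and $\CP_{\lambda_1}=\CP_{\lambda_2}=\Q$.

Each of $\pm\lambda_1$ is negative on six weights and three roots. So $\CK_{\lambda_1}=t^3\Q[t]$, on which $W_{\lambda_1}$ acts by $t\mapsto-t$. The invariants have series $q^4/(1-q^2)$.

For $\{i,j,l\}=\{1,2,3\}$, put $b_i\coloneqq x_i(3x_i+x_j)(3x_i+x_l)=6x_i^3+x_1x_2x_3$. If the smallest coordinate of a generic $\mu$ is the $i$-th one, then $e(V^{\mu<0})$ is divisible by $x_1x_2x_3b_i$. The two are proportional when the other two coordinates of $\mu$ are nearly equal. Hence
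\[
\CK_{\lambda_2}=\frac{x_1x_2x_3}{\Delta_G}\,I,\qquad I=(b_1,b_2,b_3)=(x_1^3,x_2^3,x_3^3).
\]
The ideal $I$ contains all forms of polynomial degree at least $4$, and its cubic part is the permutation representation of $W$. So $I^{\sgn}=\Delta_G\cdot(S_T^W)^{>0}$, and $\CK_{\lambda_2}^W$ has series $q^3(h-1)$. For the seven-dimensional cone over the GIT moduli space of plane quartics, we find
\[
P(\mathrm{Sym}^4\C^3,\mathrm{SL}_3)=h-\frac{q^4}{1-q^2}-q^3(h-1)=1+q^2+q^3 .
\]

\end{document}
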